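# Equilibria and edge universality of rank-based diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all stationary gap laws of the infinite Atlas model: they are the mixtures of the laws $\Pi_a=\bigotimes_k\mathrm{Exp}(2+ka)$, $a\ge0$. Started from a configuration $(x_k)$, the gaps converge to $\Pi_a$ if and only if $(\log k)/x_k\to a$. We prove analogous results for general bounded rank-dependent drifts and volatilities, where no formula for the stationary laws is available. For finite systems we prove a dimension-free locality estimate, and deduce that the Poisson–Dirichlet phase transition of Chatterjee and Pal holds with rank-dependent volatilities. The main tool is that expected collision local times, after a linear correction, are convex in the square root of time.

## 1. Introduction

### 1.1 The model

Consider $n\le\infty$ particles on the line, where the $k$-th lowest has drift $g_k$ and volatility $\sigma_k\in(0,\bar\sigma]$. The ranked positions $X_1\le X_2\le\cdots$ satisfy (see [IPBKF, Sa])

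$$X_k(t)=x_k+g_kt+\sigma_kB_k(t)+K_{k-1}(t)-K_k(t).\tag{1}$$

The $B_k$ are independent Brownian motions, independent of $x$, and $K_0=K_n=0$. Each $K_k$ is continuous, nondecreasing, starts at $0$, and increases only when the gap $Z_k=X_{k+1}-X_k$ vanishes. Write $f[s,t]=f(t)-f(s)$ and

$$G_k=\sum_{i\le k}g_i,\qquad W_k=\sum_{i\le k}\sigma_iB_i,\qquad \bar X_k=\frac1k\sum_{i\le k}X_i,\qquad \alpha_k(v)=G_k-kv .$$

Thus $k\bar X_k[0,t]=G_kt+W_k(t)-K_k(t)$. Subtracting a constant from all drifts changes neither $Z$ nor $K$.

**Finite systems.** For $n<\infty$, call $\alpha_k=\alpha_k(G_n/n)$ the *fluxes*. If $\alpha_1,\dots,\alpha_{n-1}>0$, then $Z$ has a unique stationary law $\pi^n(\alpha,\sigma)$ and converges to it from every initial state [HW, IPBKF]. For constant volatility $\sigma$ this law is $\bigotimes_{k<n}\mathrm{Exp}(2\alpha_k/\sigma^2)$ [PP]. By *the $n$-system with fluxes $\alpha$* we mean the one with $G_k=\alpha_k$ for $k<n$ and $G_n=0$.

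**Infinite systems.** For $n=\infty$ we always assume $\sup|g_k|<\infty$ and $\inf\sigma_k>0$. The *truncation* $X^m$ is the $m$-particle system with data $(x_k,g_k,\sigma_k,B_k)_{k\le m}$. It decreases in $m$. We call $x$ *admissible* if the limit is almost surely finite at all times. The limit $X$ then solves (1). It is Sarantsev's approximative version [Sa], and it is what we mean by the infinite system. The usual condition

$$\sum_k e^{-\lambda x_k^2}<\infty\quad\text{for all }\lambda>0\tag{2}$$

implies admissibility [Sa]. Stationary gap laws are understood to be carried by admissible configurations. Weak convergence refers to the product topology.

The *infinite Atlas model* has $g=(1,0,0,\dots)$, $\sigma_k\equiv1$, and state space (2). Its equation for labelled particles is well posed in law, and its ranked particles have the law of $X$ [Sa].

### 1.2 Previous results

*Stationary laws.* Pal and Pitman [PP] showed that $\Pi_0$ is stationary for the infinite Atlas model and conjectured uniqueness. Sarantsev and Tsai [ST] disproved this by finding the laws $\Pi_a$, $a>0$. Banerjee and Budhiraja [BB2] proved that each $\Pi_a$ is extremal and that, under an integrability condition, there are no other stationary *product* laws. They left the characterization of all extremal laws open. For particles with independent increments, the analogous problem was treated by Ruzmaikina and Aizenman [RA].

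*Domains of attraction.* Convergence to $\Pi_0$ is known for initial gaps dominating $\Pi_0$ [Sa], and under conditions of Dembo, Jara and Olla [DJO] that require $x_k\gg\sqrt k\log k$. Banerjee and Budhiraja [BB1] gave sufficient conditions for convergence of *time averages*. For $a>0$, the first $d$ initial gaps must be within $\ell^1$-distance $o(\log d/\log\log d)$ of a sample from $\Pi_a$. They describe the characterization of these domains as a longstanding open problem.

*Large markets.* In the equity models of Banner, Fernholz and Karatzas [BFK], both drift and volatility depend on rank. Chatterjee and Pal [CP] found a Poisson–Dirichlet phase transition for constant volatility, using the product formula. That formula extends only to variances that are affine in the rank [IPBKF]. For general mean-field volatilities, Jourdain and Reygner [JR] therefore studied the opposite order of limits, $n\to\infty$ before $t\to\infty$.

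### 1.3 New results

**Theorem 1 (infinite Atlas model).**

(a) The stationary gap laws are exactly the mixtures of the $\Pi_a$, $a\in[0,\infty)$.

(b) Let $x$ satisfy (2) and let $a\ge0$. Then $Z(t)\Rightarrow\Pi_a$ as $t\to\infty$ if and only if $(\log k)/x_k\to a$.

Part (a) has no moment or independence assumption. Part (b) gives convergence without time averaging, which answers a question in [BB1].

In general, say that $x$ *has speed $v$* if $X_k(t)/t\to v$ in probability for every $k$. Let $\mathcal V=\{v:\alpha_k(v)>0\text{ for all }k\}$, which is a half-line.

**Theorem 2 (general infinite systems).**

(a) For $v\in\mathcal V$, the limit $\pi_v=\lim_N\pi^N(\alpha(v),\sigma)$ exists and is stationary, and $\pi_v$-almost every configuration has speed $v$.

(b) Every stationary gap law is a mixture of the $\pi_v$, $v\in\mathcal V$, in a unique way.

(c) For admissible $x$ and $v\in\mathcal V$, we have $Z(t)\Rightarrow\pi_v$ if and only if $x$ has speed $v$.

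**Theorem 3 (locality).** Suppose $0<\alpha_i\le bi$ for all $i<n$, and let $k<N\le n<\infty$. There is a coupling of $Z\sim\pi^n(\alpha,\sigma)$ and $Z^\circ\sim\pi^N(\alpha,\sigma)$ with

$$E\Big[1\wedge\max_{i\le k}|Z_i-Z_i^\circ|\Big]\le CN^{-1/13},$$

where $C$ depends only on $k$, $b$, $\bar\sigma$ and $\min_{i\le k}\alpha_i$.

Now consider $n$ stocks whose $k$-th largest log-capitalization has drift $\delta_k(n)$ and volatility $\sigma_k(n)\in(0,\bar\sigma]$. Let $X_k$ be minus this log-capitalization. Then $\alpha_k(n)=\sum_{i\le k}(\bar\delta(n)-\delta_i(n))$, where $\bar\delta(n)$ is the mean drift. Assume $\alpha_k(n)>0$ for $k<n$, and let $\mu_k=e^{-X_k}/\sum_je^{-X_j}$ be the stationary market weights.

**Theorem 4 (phase transition).** Suppose that for each fixed $k$,

$$\bar\delta(n)-\delta_k(n)\to\eta\in[0,\infty],\qquad\sigma_k(n)\to\sigma>0 .$$

Put $\theta=2\eta/\sigma^2$. If $\eta<\infty$, assume $\alpha_k(n)\le bk$ for some constant $b$. If $\theta<1$, assume also that for some $c>0$, $\gamma\in(0,1)$ and all large $n$,

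$$\sum_{i\le k}\sigma_i(n)^2-2\alpha_k(n)\ge ck\qquad(k\le\gamma n).\tag{3}$$

Then, as $n\to\infty$:

- if $\theta=0$, then $\mu_1\to1$ in probability;
- if $0<\theta<1$, then $(\mu_k)$ converges in law in $\ell^1$ to the Poisson–Dirichlet law $\mathrm{PD}(\theta,0)$;
- if $\theta\ge1$, then $\mu_1\to0$ in probability.

The hypotheses of the main theorem of [CP] imply these. The second counterexample in [CP] shows that (3) cannot simply be dropped. All hypotheses hold for stable mean-field models $\delta_k(n)=\delta(k/n)$, $\sigma_k(n)=s(k/n)$ with $\delta$ and $s>0$ continuous.

The new ingredient is Lemma 6, a particle analogue of the Aronson–Bénilan and Li–Yau inequalities. It forces collision local times to grow almost linearly, whatever the rest of the system does. The monotonicity and convexity of reflection maps in Section 2 are familiar from queueing theory. Synchronous couplings were used for these models in [Sa, BB1].

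## 2. Pathwise facts

Fix $N<\infty$. For a càdlàg driving path $y$ with $y(0)$ ordered, consider the problem $X_k=y_k+K_{k-1}-K_k$ with the constraints of (1). We use the standard properties of the Harrison–Reiman reflection map ([HR], [CY, §7.2]). The solution exists, is unique, and is Lipschitz in $y$ in the supremum norm. Moreover, $K$ is the least nonnegative nondecreasing family that keeps $X$ ordered.

For piecewise constant $y$, at each jump one adds the increment of $y$ and then takes the Euclidean projection onto the cone $\{x_1\le\dots\le x_N\}$. We call this *the scheme*. By the Lipschitz property, it converges uniformly when a continuous $y$ is discretized ever more finely.

In terms of the partial sums $S_k=k\bar X_k$, with $S_0=0$, the projection replaces $(S_k)_{0\le k\le N}$ by its greatest convex minorant. Each coordinate of the minorant is a minimum of convex combinations of the $S_j$, so it is concave and nondecreasing in $S$. Hence **$\bar X_k(t)$ is a concave function of $y$**, and $\bar X_N(t)$ is a linear one. Note also that

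$$Z_k=(k+1)\bar X_{k+1}-2k\bar X_k+(k-1)\bar X_{k-1}.\tag{4}$$

**Lemma 5.** Let $X,X'$ be $N$-particle solutions on $[s,t]$ whose continuous driving paths have the same increments in coordinates $1,\dots,N-1$. Put $H_k=\bar X_k-\bar X'_k$ and $D_k=Z_k-Z'_k$.

(a) $H_k(t)$ lies in the convex hull of $H_1(s),\dots,H_N(s)$ and $\{H_N(u):s\le u\le t\}$.

(b) Fix $k<N$. Let $\kappa_j=\min(j/k,1)-j/N$ and $\Phi=\sum_{0<j<N}\kappa_jD_j^+$. With $V^+$ denoting positive variation on $[s,t]$,

$$V^+(H_k)+\Phi(t)\le V^+(H_N)+\Phi(s).$$

In particular, if $Z(s)\le Z'(s)$ and $H_N$ is nonincreasing, then $Z\le Z'$ throughout and every $H_k$ is nonincreasing.

(c) If $X(s)=X'(s)$ and $H_N[u,u']\le d$ for all $s\le u\le u'\le t$, then $Z_k(t)\le Z'_k(t)+4kd$.

*Proof.* It suffices to prove (a) and (b) for the scheme, since $V^+$ is lower semicontinuous.

The convex minorant is the limit of cyclically repeating the updates $S_j\leftarrow\min\{S_j,(S_{j-1}+S_{j+1})/2\}$, $0<j<N$. Indeed, the iterates decrease, stay above the minorant, and have a convex limit. Apply one update to both systems. The number $\min(p,q)-\min(p',q')$ lies between $p-p'$ and $q-q'$. So $jH_j$ changes by some $\epsilon$ between $0$ and $D_j/2$. The new $H_j$ is thus a convex combination of the old $H_{j-1},H_j,H_{j+1}$, with no weight on $H_0$. This proves (a).

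The update changes $D_j$ by $-2\epsilon$ and $D_{j\pm1}$ by $\epsilon$. If $\epsilon\le0$, neither $\Phi$ nor $H_k$ increases. If $\epsilon>0$, then $\Phi$ changes by at most $\epsilon(\kappa_{j-1}-2\kappa_j+\kappa_{j+1})=-(\epsilon/k)1_{j=k}$, which offsets the increase of $H_k$. Adding a driving increment $\Delta H_N$ changes only $D_{N-1}$ among the $D_j$, by $N\Delta H_N$. Since $\kappa_{N-1}=1/N$, this raises $\Phi$ by at most $(\Delta H_N)^+$. This proves (b).

For (c), modify the last driving coordinate of $X'$ to obtain a solution $X''$ for which $\bar X''_N-\bar X'_N$ is the running minimum of $H_N$. Then $Z''\le Z'$ by (b), and $|\bar X_j-\bar X_j''|\le d$ by (a). Now use (4). ∎

The first $N$ particles of a larger system solve the $N$-particle problem with $-K_N$ added to the last driving coordinate. By Lemma 5(b), the truncations therefore satisfy

$$Z^{m+1}\le Z^m,\qquad K_k^{m+1}-K_k^m\text{ is nondecreasing in }t.\tag{5}$$

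For admissible $x$, the convergence $K^m\uparrow K$ is thus locally uniform, and the limit solves (1).

Any nondecreasing family that keeps the infinite system ordered also keeps each truncation ordered, so it dominates each $K^m$. Hence $K$ is the least such family. By concatenation, $K[s,s+\cdot]$ is then the least family for the problem restarted from $X(s)$. So $X(s)$ is almost surely admissible, and the Markov property holds.

## 3. Convexity in $\sqrt t$ and its consequences

In this section $n\le\infty$, and $b$ satisfies $G_k\le bk$ for all $k$. Define the nondecreasing process

$$Q_N(t)=(b-G_N/N)t+K_N(t)/N=bt-\bar X_N[0,t]+W_N(t)/N .$$

**Lemma 6.** Let $x$ be deterministic and admissible, and put $q_N(t)=EQ_N(t)$. Then $s\mapsto q_N(s^2)$ is finite and convex on $[0,\infty)$, and

$$\operatorname{Var}\bar X_N(t)\le\bar\sigma^2t/N,\qquad E|Q_N(t)-q_N(t)|\le2\bar\sigma\sqrt{t/N}.\tag{6}$$

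*Proof.* Subtract $b$ from all drifts, so that $b=0$ and $G_k\le0$. First let $n<\infty$, and run the scheme with $M$ equal steps up to time $t=s^2$. In law, step $i$ adds

$$\frac{s^2G_k}{M}+\frac s{\sqrt M}\sum_{j\le k}\sigma_j\xi^i_j$$

to $S_k$, where the $\xi^i_j$ are independent standard Gaussians. For fixed $\xi$ this is concave in $s$. The convex minorant is a concave nondecreasing map. By induction, the final value of each $S_k$ is concave in $s$, and so is its mean.

Projections are $1$-Lipschitz in $\ell^2$. By Cauchy–Schwarz, the final configuration is a $\bar\sigma\sqrt t$-Lipschitz function of $\xi$, and $\bar X_N$ is $\bar\sigma\sqrt{t/N}$-Lipschitz. The Gaussian Poincaré inequality gives the variance bound.

Now let $M\to\infty$ and, if $n=\infty$, pass to the limit of truncations. Random variables with bounded variances that converge in law to a finite limit are bounded in $L^2$. So the means converge and the variance bound persists. Finally, $q_N(t)=-E\bar X_N[0,t]$ and $\operatorname{Var}(W_N(t)/N)\le\bar\sigma^2t/N$. ∎

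These bounds are uniform in $x$. We can therefore restart the process at a different time for each time scale.

**Lemma 7.** Allow any admissible random initial condition. Let $N\ell\ge1$, $\varepsilon=(N\ell)^{-1/3}$, $L=2^j\ell$ and $t\ge2L(NL)^{1/3}$. Then

$$E\Big(e^{-3\varepsilon}\,\frac{Q_N[t-L,t]}L-\frac{Q_N[t-\ell,t]}\ell\Big)^+\le35\bar\sigma\varepsilon.\tag{7}$$

Consequently, for $w\le b$ and $C_0=3(b-w)+35\bar\sigma$,

$$E\big(\alpha_N(w)\ell-K_N[t-\ell,t]\big)^+\le C_0(N\ell)^{2/3}+\frac\ell L\,E\big(\alpha_N(w)L-K_N[t-L,t]\big)^+.\tag{8}$$

*Proof.* Put $\ell_i=2^i\ell$, $\varepsilon_i=(N\ell_i)^{-1/3}$ and $A_i=Q_N[t-\ell_i,t]/\ell_i\ge0$. Fix $i<j$, let $T=\ell_i/\varepsilon_i\ge\ell_i$, and condition on the past at time $t-2\ell_i-T\ge0$.

Let $\Delta_1$ and $\Delta_2$ be the increments of $Q_N$ over $[t-2\ell_i,t-\ell_i]$ and $[t-\ell_i,t]$, and let $m_1,m_2\ge0$ be their conditional means. Convexity gives

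$$m_2\ge\frac{\sqrt{T+2\ell_i}-\sqrt{T+\ell_i}}{\sqrt{T+\ell_i}-\sqrt T}\,m_1\ge\sqrt{\frac T{T+\ell_i}}\;m_1\ge e^{-\varepsilon_i/2}m_1 .$$

By (6),

$$E(e^{-\varepsilon_i/2}\Delta_1-\Delta_2)^+\le8\bar\sigma\sqrt{3T/N}\le14\bar\sigma\ell_i\varepsilon_i .$$

Since $A_{i+1}=(\Delta_1+\Delta_2)/(2\ell_i)$ and $A_i=\Delta_2/\ell_i$, we get $E(e^{-\varepsilon_i/2}A_{i+1}-A_i)^+\le7\bar\sigma\varepsilon_i$. Chaining these inequalities and using $\sum_i\varepsilon_i\le5\varepsilon$ gives (7).

For (8), put $u=b-w\geq0$. Then $N\ell_i(u-A_i)=\alpha_N(w)\ell_i-K_N[t-\ell_i,t]$, and

$$(u-A_0)^+\le3\varepsilon u+(u-A_j)^++(e^{-3\varepsilon}A_j-A_0)^+.\qquad∎$$

When $N\ell<1$, the left side of (8) is trivially at most $C_0(N\ell)^{2/3}$. Below, $q_N'$ is the right derivative.

**Corollary 8.** Let $\ell>0$.

(a) In a finite stationary system, $EK_N(\ell)=\alpha_N\ell$ and $E|K_N(\ell)-\alpha_N\ell|\le2C_0(N\ell)^{2/3}$, where $w=G_n/n$.

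(b) Let $x$ be deterministic and $t_j\to\infty$. Suppose that $\liminf_j\inf\{q_N'(u):t_j-t_j^{3/4}\le u\le t_j\}\ge b-w$. Then for every $r\ge0$,

$$\limsup_jE\big(\alpha_N(w)\ell-K_N[t_j-r-\ell,t_j-r]\big)^+\le C_0(N\ell)^{2/3}.\tag{9}$$

(c) If $x$ has speed $w$, then $EK_N[t-\ell,t]\to\alpha_N(w)\ell$ as $t\to\infty$, and

$$\limsup_{t\to\infty}E\big|K_N[t-\ell,t]-\alpha_N(w)\ell\big|\le2C_0(N\ell)^{2/3}.$$

*Proof.* (a) The gaps are tight and $\bar X_n(t)/t\to w$, so $K_N(t)/t\to\alpha_N$ in probability. The ergodic theorem gives $EK_N(\ell)=\alpha_N\ell$. Let $L\to\infty$ in (8), and use $E|Y|=2EY^+-EY$.

(b) In (8), take $t=t_j-r$ and $L\in[t^{2/3},2t^{2/3})$. By (6) and the hypothesis, the last term tends to $0$.

(c) By (6), $q_N(t)/t\to b-w$. A convex function $\psi$ with $\psi(s)/s^2\to u$ satisfies $\psi'(s)/(2s)\to u$. Hence $q_N'(t)\to b-w$, which gives the convergence of the means. Now use (b). ∎

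These estimates also control the gaps. If $\alpha>0$, then

$$P\big(Z_k\text{ has no zero in }[t-\ell,t]\big)\le\frac{E(\alpha\ell-K_k[t-\ell,t])^+}{\alpha\ell}.\tag{10}$$

If there is a zero, starting from the last one shows that $Z_k(t)$ is at most $|g_{k+1}-g_k|\ell$ plus the oscillation of $\sigma_{k+1}B_{k+1}-\sigma_kB_k$ on $[t-\ell,t]$. So $Z_k$ is tight in case (a), uniformly over bounded parameters with $\alpha_k$ bounded below. In case (c), $Z_k(t)$ is tight as $t\to\infty$ whenever $\alpha_k(w)>0$.

We will also use an elementary bound. Suppose $b\ge0$ and $\phi(t)+bt$ is nondecreasing, and cut an interval into pieces $I$ of length $h$. On that interval,

$$\sup_{u\le u'}\big(-\phi[u,u']\big)\le2bh+\sum_I(\phi[I])^-,\qquad\operatorname{osc}\phi\le2bh+\sum_I|\phi[I]|.\tag{11}$$

**Lemma 9.** Under $\pi^n(\alpha,\sigma)$, with $\alpha_0=\alpha_n=0$,

$$P(Z_k<z)\le\frac{4z(\alpha_{k-1}+2\alpha_k+\alpha_{k+1})}{\sigma_k^2+\sigma_{k+1}^2},\qquad E(\bar X_n-X_1)\le\sum_{k<n}\frac{\bar\sigma^2}{2\alpha_k}.$$

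*Proof.* Apply Itô's formula to $\frac12((z-Z_k)^+)^2$ and take stationary expectations. The first derivative is bounded by $z$. By Corollary 8(a), the finite-variation part of $Z_k$ has expected variation at most $2(\alpha_{k-1}+2\alpha_k+\alpha_{k+1})$ per unit time. This gives the first bound.

Next, $\bar X_n(t)-X_1(t)$ is convex in the driving path. By Jensen's inequality, its mean can only increase if we add independent Brownian motions that raise all volatilities to $\bar\sigma$. Start both systems from $\bigotimes\mathrm{Exp}(2\alpha_k/\bar\sigma^2)$, which is stationary for the second. Let $t\to\infty$ and use Fatou's lemma. ∎

## 4. Locality: proof of Theorem 3

Assume $N<n$. Let $X$ and $X^\circ$ be the stationary $n$-system and $N$-system with fluxes $\alpha$, driven by the same Brownian motions. The first $N$ particles of $X$ have the driving increments of $X^\circ$, with $-N\phi$ added to the last coordinate, where

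$$\phi(t)=(K_N(t)-\alpha_Nt)/N.\tag{12}$$

Cut time into intervals $I=[s,s+h]$. For $u\in I$, define

$$\tilde\phi(u)=\phi(s)+\phi[I]\,K_N[s,u]/K_N[I],$$

with $\tilde\phi=\phi$ on $I$ if $K_N[I]=0$. Then $|\phi-\tilde\phi|\le bh$, and the variation of $\tilde\phi$ on $I$ is $|\phi[I]|$. By Corollary 8(a), its expected variation per unit time is at most $C(Nh)^{-1/3}$.

Let $\tilde X$ be the $N$-particle solution started from $(X_i(0))_{i\le N}$, with $\tilde\phi$ in place of $\phi$. Apply Lemma 5(a) to $X$ and $\tilde X$, and Lemma 5(b), with both signs, to $\tilde X$ and $X^\circ$. This shows that each $\bar X_i-\bar X_i^\circ$ is within $bh$ of a function whose variation on $[0,T]$ is at most

$$\mathrm{TV}(\tilde\phi;[0,T])+\sum_{j<N}|Z_j(0)-Z_j^\circ(0)|.$$

Let $U$ be an independent uniform time in $[\tau,T]$. Then $(Z(U),Z^\circ(U))$ is a coupling of the two stationary laws. Averaged over $U$, the variation on $[U-\tau,U]$ is at most $\tau/(T-\tau)$ times the variation on $[0,T]$. The initial term is almost surely finite. So by (4), for $T$ large and $i\le k$,

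$$E\big[1\wedge\operatorname{osc}_{[U-\tau,U]}(Z_i-Z_i^\circ)\big]\le C\big(h+\tau(Nh)^{-1/3}\big).$$

By (10), outside an event of probability $C\tau^{-1/3}$, both $Z_i$ and $Z_i^\circ$ vanish somewhere in $[U-\tau,U]$. Their difference then has a zero in this window, so its absolute value at $U$ is at most its oscillation. Take $h=N^{-1/13}$ and $\tau=N^{3/13}$. ∎

**Corollary 10.** If $0<\alpha_k\le bk$ for all $k$, then $\pi^\infty(\alpha,\sigma)=\lim_N\pi^N(\alpha,\sigma)$ exists. Suppose $n_j\to\infty$, $\alpha^j_k\to\alpha_k$ and $\sigma^j_k\to\sigma_k>0$ for each $k$, with $0<\alpha_k^j\le bk$ and $\sigma^j_k\le\bar\sigma$. Then $\pi^{n_j}(\alpha^j,\sigma^j)\Rightarrow\pi^\infty(\alpha,\sigma)$.

*Proof.* By Theorem 3, the marginals of $\pi^N(\alpha,\sigma)$ are Cauchy. For fixed $N$, the laws $\pi^N(\alpha^j,\sigma^j)$ are tight by the remark after (10). Their limit points are stationary for the limiting parameters, by continuity of the reflection map, and so equal $\pi^N(\alpha,\sigma)$. Apply Theorem 3 uniformly in $j$. ∎

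## 5. Market weights: proof of Theorem 4

Normalize so that $G_k=\alpha_k(n)$.

**The case $\eta=\infty$.** The process $X_1+\log\sum_ke^{-X_k}$ is bounded and stationary, and $EX_1[0,1]=0$. Itô's formula and summation by parts give

$$E\sum_{k<n}\alpha_k(\mu_k-\mu_{k+1})=\tfrac12E\sum_k\sigma_k^2\mu_k(1-\mu_k)\le\bar\sigma^2/2 .$$

Hence $E(\mu_k-\mu_{k+1})\to0$ for each $k$. As $\mu_N\le1/N$ for every $N$, we get $\mu_1\to0$.

**The top ranks.** Put $r_k=\mu_k/\mu_1$. If $0<\theta<\infty$, Corollary 10 shows that the gaps converge to independent $\mathrm{Exp}(k\theta)$ variables. Equivalently,

$$(r_k)\Rightarrow\big((\Gamma_1/\Gamma_k)^{1/\theta}\big)$$

in finite-dimensional distributions, where the $\Gamma_k$ are the arrival times of a unit Poisson process. For $\theta\ge1$ the limit is not summable, so $\mu_1\to0$. For $0<\theta<1$ its normalization is $\mathrm{PD}(\theta,0)$ [PY]. For $\theta=0$, Lemma 9 gives $Z_1\to\infty$ in probability, so $r_2\to0$.

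It remains to prove, for $\theta<1$ and $\zeta>0$, that

$$\lim_{N\to\infty}\limsup_{n\to\infty}P\Big(\sum_{k>N}r_k>\zeta\Big)=0.\tag{13}$$

**The remaining ranks.** Let $m=\lfloor\gamma n\rfloor>N$, $D=\sum_{N<k\le m}e^{-X_k}$ and $\rho=De^{\bar X_N}/N$. For each $n$, the process $\rho$ is stationary and bounded.

In Itô's formula for $D$, the interior collision terms cancel and the $dK_m$ term is nonnegative. Put $d_k=\frac12(\sum_{i\le k}\sigma_i^2-2\alpha_k-ck)$. By (3), $0\le d_k\le\bar\sigma^2k/2$ for $k\le m$. Also $\sigma_k^2/2-g_k=c/2+d_k-d_{k-1}$. Summation by parts gives

$$dD\ge\tfrac c2D\,dt-e^{-X_N}\big(\tfrac12\bar\sigma^2N\,dt+dK_N\big)+dM,\qquad d\langle M\rangle\le\bar\sigma^2e^{-X_N}D\,dt,$$

where $M$ is a local martingale.

For $A>0$, set $\Lambda(t)=AN\exp(-\min_{u\le t}\bar X_N(u))$. This is nondecreasing, and $e^{-X_N}\le\Lambda/(AN)$. Therefore

$$d\log(\Lambda+D)\ge\frac c2\,\frac D{\Lambda+D}\,dt-\frac{\bar\sigma^2N\,dt+dK_N}{AN}+d\tilde M,$$

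where $\tilde M$ is a martingale.

Let $\omega=\operatorname{osc}_{[0,1]}\bar X_N$. By Corollary 8(a) and (11) with $h=1/\lceil N^{1/4}\rceil$, we have $E\omega\le CN^{-1/4}$. The increment of $\log(\Lambda+D)$ on $[0,1]$ is at most $\omega$ plus that of $\log(A+\rho)$, and the latter has mean zero. Thus

$$\frac c2\,E\int_0^1\frac D{\Lambda+D}\,dt\le CN^{-1/4}+\frac{\bar\sigma^2+b}A .$$

On $\{\rho(t)\ge A,\ \omega\le1\}$ the integrand is at least $1/(1+e)$. Hence $P(\rho\ge A)\le C(A^{-1}+N^{-1/4})$, uniformly in large $n$.

Since $r_k$ decreases in $k$, for large $n$ we have

$$\sum_{k>N}r_k\le\frac2\gamma\,\rho\,Ne^{-(\bar X_N-X_1)}.$$

If $\theta=0$ and $N\ge2$, then $\bar X_N-X_1\to\infty$ in probability. If $0<\theta<1$, then $\bar X_N-X_1$ converges in law to $(\theta N)^{-1}\sum_{k\le N}\log(\Gamma_k/\Gamma_1)$, which is $\theta^{-1}\log N+O(1)$ almost surely. In both cases (13) follows. ∎

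## 6. Infinite systems: proof of Theorem 2

### 6.1 Stationarity of $\pi_v$

The limit $\pi_v$ exists by Corollary 10. To prove stationarity we must show that distant particles have no influence in finite time.

Normalize so that $v=0$. Let $Y$ be the stationary $n$-system with fluxes $\alpha(0)$ and $Y_1(0)=0$; denote its collision terms by $K^Y$ and its gaps by $Z^Y$. For $m<n$, let $Y'$ be its $m$-particle truncation. By Lemma 5(b), $Y_k\le Y_k'$. We claim that, for fixed $k$ and $t$,

$$Y_k'(t)-Y_k(t)\to0\text{ in probability as }m\to\infty,\text{ uniformly in }n>m.\tag{14}$$

Fix $\varepsilon>0$. Lemma 9 gives $P(Z^Y_i(0)<\varepsilon/i)\le C\varepsilon$. Apply Markov's inequality to $\sum_{i\le m/2}i^{-1}1\{Z^Y_i(0)<\varepsilon/i\}$. With probability at least $1-2C\varepsilon$,

$$\bar Y_m(0)\ge\frac12\sum_{i\le m/2}Z^Y_i(0)\ge\frac\varepsilon4\log(m/2).$$

Put $p=8/\varepsilon$ and $J(t)=\int_0^tpe^{-pY_m}dK^Y_m$. The variables $K^Y_m(t)/m$ and $\sup_{u\le t}|\bar Y_m[0,u]|$ have bounded means, and $Y_m\ge\bar Y_m$. On the event above, $J(t)$ is therefore $O(1/m)$ in probability. So

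$$P(J(t)\ge m^{-1/2})\le2C\varepsilon+o(1).$$

Let $\Psi=\sum_{i\le m}(e^{-pY_i}-e^{-pY_i'})$, a sum of nonnegative terms with $\Psi(0)=0$. The interior collision terms cancel in Itô's formula, giving $d\Psi\le C_p\Psi\,dt+dJ+dM$ with $M$ a local martingale. Let $\tau$ be the time at which $J$ reaches $m^{-1/2}$. Localization and Gronwall's inequality give $E\Psi(t\wedge\tau)\le e^{C_pt}m^{-1/2}$. Since $Y_k(t)$ is tight uniformly in $n$ and $\varepsilon$ is arbitrary, (14) follows.

As $n\to\infty$, $Y'$ converges in law to the truncation $X^m$ started from $\pi_v$. By (14), the decreasing sequence $X_1^m(t)$ is tight, so $\pi_v$-almost every configuration is admissible. Also by (14), $(Z^Y(t),K_1^Y(t))\Rightarrow(Z(t),K_1(t))$. Hence $\pi_v$ is stationary.

Fatou's lemma and Corollary 8(a) give $E|K_1(t)-\alpha_1(v)t|\le Ct^{2/3}$. Since $K_1$ has stationary increments,

$$E_{\pi_v}K_1(1)=\alpha_1(v),\qquad X_1(t)/t\to v\text{ in probability under }\pi_v.\tag{15}$$

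In particular, the $\pi_v$ are distinct. Applying Lemma 5(b) to the finite systems and passing to the limit gives

$$\pi_w\preceq\pi_v\quad\text{for }w<v,\tag{16}$$

where $\preceq$ is coordinatewise stochastic order.

### 6.2 Forgetting the initial condition

Let $v^*=\inf_kG_k/k=\sup\mathcal V$.

**Proposition 11.** Fix $w<v^*$, $C_0$, $k$ and $\zeta>0$. The following holds for all sufficiently large $N$. Suppose $Z(t)$ is tight as $t\to\infty$, and (9) holds along some $t_j\to\infty$ for all $r\ge0$ and $\ell>0$. Let $X^\circ$ be the stationary $N$-system with fluxes $\alpha(w)$, driven by the same Brownian motions. Then

$$\limsup_jP\Big(\max_{i\le k}\big(Z_i(t_j)-Z_i^\circ(t_j)\big)>\zeta\Big)\le\zeta .$$

If (9) holds with an absolute value in place of the positive part, the conclusion holds for $|Z_i-Z_i^\circ|$.

*Proof.* Normalize so that $w=0$, and choose $b,c>0$ with $2ci\le\alpha_i(0)\le bi$ for all $i$. Constants below do not depend on $N$. Define $\phi$ by (12), and write $R=\bar X_N-X_1$, with matching superscripts for other systems.

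Let $X^+$ be the stationary system obtained from $X^\circ$ by adding $cN$ to the last drift. Its fluxes are $\alpha_i-ci\ge ci$. By Lemma 9, $ER^\circ$ and $ER^+$ are at most $C\log N$.

For $H_i=\bar X_i-\bar X_i^+$ we have $R-R^+=H_N-H_1$ and $H_i\ge H_N-R$. So Lemma 5(a) gives, for $s'<s$,

$$R(s)\le R^+(s)+\max\Big\{R(s')-\phi[s',s]-c(s-s'),\ \sup_{s'\le u\le s}\big(-\phi[u,s]-c(s-u)\big)\Big\}.\tag{17}$$

This holds for every $N$-particle solution driven as $X^\circ$ with a term $-N\phi$ added to the last coordinate.

Put $m=\lceil\log N\rceil$, $T=m^3$, $t=t_j$ and $s=t-T$.

*Step 1: the spread at time $s$ is logarithmic.* Let $\ell_i=(1+c/(2b))^i$ and fix $M$. By (9) and Markov's inequality,

$$-\phi[s-\ell_i,s]\le c\ell_i/2\qquad(0\le i\le M)$$

outside an event whose probability has upper limit at most $\sum_iC(N\ell_i)^{-1/3}\le CN^{-1/3}$.

Since $\phi$ decreases at rate at most $b$, these inequalities imply $-\phi[s-\ell,s]\le c\ell+b$ for all $0\le\ell\le\ell_M$. Apply (17) with $s'=s-\ell_M$. The first term in the maximum is at most $R(s')-c\ell_M/2$. Let $M\to\infty$ and use tightness to obtain

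$$\limsup_jP\big(R(s)>R^+(s)+b\big)\le CN^{-1/3}.$$

*Step 2: such a configuration is forgotten in time $T$.* For ordered $y\in\mathbb R^N$, let $X^y$ start from $y$ at time $s$, with the driving increments of $X^\circ$. Put $F_i(y)=\bar X_N^y(t)-\bar X_i^y(t)$ and $R(y)=\bar y_N-y_1$. We have three facts:

- $F_i$ is convex, by Section 2.
- $0\le F_i(0)\le F_i(y)$, by Lemma 5(b).
- $F_i(y)\le R^+(t)$ if $R(y)\le cT$, by (17) with $\phi=0$.

Convexity along the segment from $0$ to $cTy/R(y)$ gives

$$0\le F_i(y)-F_i(0)\le\frac{R(y)\,R^+(t)}{cT}\qquad\text{if }R(y)\le cT.$$

Apply this to $y=(X_i(s))_{i\le N}$ and to $X^\circ(s)$. By Step 1, the right side is of order $(\log N)^2/T$ in probability in both cases. By (4), $\max_{i\le k}|Z_i^y(t)-Z_i^\circ(t)|\to0$ in probability as $j\to\infty$ and then $N\to\infty$.

*Step 3: the remaining particles have little effect.* Apply (11) on $[s,t]$ with $h=1/m$. By (9), the largest fall $d$ of $\phi$ on $[s,t]$ satisfies

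$$\limsup_jEd\le2b/m+C_0T(N/m)^{-1/3},$$

which tends to $0$ as $N\to\infty$. Lemma 5(c) gives $Z_i(t)\le Z_i^y(t)+4id$. Together with Step 2, this proves the first claim. Under the two-sided hypothesis, (11) controls the oscillation of $\phi$, and Lemma 5(c) applies in both directions. ∎

### 6.3 Speed $v\in\mathcal V$ implies $Z(t)\Rightarrow\pi_v$

If $v<v^*$, then Corollary 8(c) and the remark after (10) verify the two-sided hypotheses of Proposition 11 along every sequence $t_j\to\infty$. Since $\pi^N(\alpha(v),\sigma)\Rightarrow\pi_v$, the claim follows.

If $v=v^*\in\mathcal V$, the infimum defining $v^*$ is not attained. So there are infinitely many $N$ with $v_N:=G_N/N<G_i/i$ for all $i<N$, and $v_N\downarrow v$ along them. For these $N$, the truncation $X^N$ has positive fluxes and speed $v_N$. As $t\to\infty$ its gaps converge to $\pi^N(\alpha(v_N),\sigma)$, and these laws converge to $\pi_v$ by Corollary 10.

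By (5), $K_i-K_i^N$ is nondecreasing. By Corollary 8(c), its mean increment on $[t-\ell,t]$ tends to $i(v_N-v)\ell$. Hence

$$\limsup_tE\operatorname{osc}_{[t-\ell,t]}(Z_k^N-Z_k)\le4k(v_N-v)\ell .$$

Since $0\le Z_k\le Z_k^N$, the difference vanishes at every zero of $Z_k^N$. By (10), for large $N$,

$$\limsup_tE\big[1\wedge|Z_k^N(t)-Z_k(t)|\big]\le4k(v_N-v)\ell+C_k\ell^{-1/3}.$$

Let $N\to\infty$ and then $\ell\to\infty$.

### 6.4 Classification

Let $\nu$ be any stationary gap law. Under $\nu$, each $K_k$ has stationary nonnegative increments. By the ergodic theorem,

$$K_k(t)/t\to\lambda_k=E[K_k(1)\mid\mathcal I]\in[0,\infty]\quad\text{a.s.},$$

where $\mathcal I$ is the invariant $\sigma$-field of the unit time shift. By (7) with $\ell=1$ and stationarity, the variables $Q_k(2^j)/2^j$ are tight. So $\lambda_k<\infty$.

Thus $\bar X_k(t)/t\to(G_k-\lambda_k)/k$ almost surely. The gaps are stationary, so this limit does not depend on $k$. By (6), it is deterministic given the initial configuration. Hence $\nu$-almost every $x$ has a speed $v(x)$, and $\alpha_k(v(x))=\lambda_k\ge0$.

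On $\{\lambda_k=0\}$ we have $K_k\equiv0$ almost surely. Condition on an $x$ for which this happens. By the least-element property, the particles above rank $k$ form the infinite system driven by $(B_i)_{i>k}$ alone. They are therefore independent of $\bar X_k(t)=\bar x_k+(G_kt+W_k(t))/k$. This is Gaussian with diverging variance, so $X_{k+1}(t)-\bar X_k(t)\to\infty$ in probability. By stationarity, such $x$ form a $\nu$-null set.

So $v(x)\in\mathcal V$ for $\nu$-almost every $x$. Section 6.3 and bounded convergence give

$$\nu=\int\pi_{v(x)}\,\nu(dx).$$

By (15), $v(x)=v$ for $\pi_v$-almost every $x$. The mixing measure is therefore necessarily the law of the speed. This completes (a) and (b).

### 6.5 Convergence to $\pi_v$ implies speed $v$

Suppose $Z(t)\Rightarrow\pi_v$, and put $f_N(t)=E\bar X_N(t)$. Tightness of the gaps and (6) give $f_N(t)-f_1(t)=O(\sqrt t)$. By (6), it suffices to prove $f_1(t)/t\to v$.

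The increment $K_1[t,t+1]$ dominates that of the $m$-particle truncation restarted at time $t$. By continuity of the finite reflection map,

$$\liminf_tEK_1[t,t+1]\ge E_{\pi_v}K_1^m(1).$$

By (15), the right side increases to $\alpha_1(v)$. Hence $\limsup f_1(t)/t\le v$.

Suppose that $\liminf f_1(t)/t<w<v$. Then for each $N$ there are times $s_j\to\infty$ with $q_N'(s_j)\ge b-w$. By Lemma 6, $\sqrt t\,q_N'(t)$ is nondecreasing. So Corollary 8(b) applies along $t_j=s_j+2s_j^{3/4}$. Since $Z(t_j)\Rightarrow\pi_v$, Proposition 11 with $N\to\infty$ gives $\pi_v\preceq\pi_w$. With (16) this forces $\pi_v=\pi_w$, contradicting (15). This proves (c). ∎

## 7. The Atlas model: proof of Theorem 1

Here $\alpha_k(v)=1-kv$, so $\mathcal V=(-\infty,0]$ and $\pi_{-a/2}=\Pi_a$. Part (a) follows from Theorem 2(a) and (b). For (b), by Theorem 2(c), we must show that $x$ has speed $-a/2$ if and only if $(\log k)/x_k\to a$.

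Put $y_k=\sqrt{2\log k}$ and $\Xi(s)=\max_k(sy_k-x_k)$. The maximum exists because (2) implies $x_k/y_k\to\infty$.

Each labelled particle is a free Brownian particle $x_i+\beta_i(t)$ plus a nonnegative drift term, and these terms sum to $t$. Let $M_N(t)$ be the $N$-th lowest free particle. For $k\le N$,

$$M_1(t)\le\bar X_k(t)\le M_N(t)+t/N.\tag{18}$$

For fixed $N$, the variables $(M_N(t)+\Xi(\sqrt t))/\sqrt t$, $t\ge1$, are tight. For the lower bound,

$$P\big(\exists k:\beta_k(t)<-\sqrt t\,(y_k+r)\big)\le\sum_kk^{-1}e^{-ry_k-r^2/2}\to0\quad(r\to\infty).$$

For the upper bound, the $N$-th lowest of $k\ge N$ standard Gaussians differs from $-y_k$ by a quantity that is tight in $k$. Apply this with $k$ equal to the larger of $N$ and a maximizer for $\Xi(\sqrt t)$.

Letting $N\to\infty$ in (18), we get $(\bar X_k(t)+\Xi(\sqrt t))/t\to0$ in probability for every $k$. So $x$ has speed $-a/2$ if and only if

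$$\Xi(s)/s^2\to a/2.\tag{19}$$

If $(\log k)/x_k=y_k^2/(2x_k)\to a$, then (19) follows by maximizing a quadratic, since $y_{k+1}-y_k\to0$.

Conversely, assume (19). For $a'>a$, take $s=y_k/a'$ in the inequality $x_k\ge sy_k-\Xi(s)$. This gives $x_k\ge y_k^2/(2a')$ for large $k$, which settles the case $a=0$.

For $a>0$ it gives $x_k\ge(1-o(1))y_k^2/(2a)$. Let $k(s)$ be a maximizer for $\Xi(s)$, and put $z=y_{k(s)}/s$. Then $k(s)\to\infty$, and

$$z-(1-o(1))\frac{z^2}{2a}\ge\frac a2-o(1).$$

Hence $y_{k(s)}\sim as$ and $x_{k(s)}\sim as^2/2$. Given a large $k$, take $s=(1+\varepsilon)y_k/a$. Then $k(s)\ge k$, so

$$x_k\le x_{k(s)}=(1+o(1))(1+\varepsilon)^2\,\frac{y_k^2}{2a}.$$

Thus $x_k\sim(\log k)/a$. ∎

## References

[BB1] S. Banerjee, A. Budhiraja. Domains of attraction of invariant distributions of the infinite Atlas model. *Ann. Probab.* 50 (2022). arXiv:2103.10508.

[BB2] S. Banerjee, A. Budhiraja. Extremal invariant distributions of infinite Brownian particle systems with rank dependent drifts. *Probab. Theory Related Fields* (2024). arXiv:2207.08331.

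[BFK] A. Banner, R. Fernholz, I. Karatzas. Atlas models of equity markets. *Ann. Appl. Probab.* 15 (2005).

[CP] S. Chatterjee, S. Pal. A phase transition behavior for Brownian motions interacting through their ranks. *Probab. Theory Related Fields* 147 (2010). arXiv:0706.3558.

[CY] H. Chen, D. Yao. *Fundamentals of Queueing Networks.* Springer, 2001.

[DJO] A. Dembo, M. Jara, S. Olla. The infinite Atlas process: convergence to equilibrium. *Ann. Inst. H. Poincaré Probab. Statist.* 55 (2019).

[HR] J. M. Harrison, M. Reiman. Reflected Brownian motion on an orthant. *Ann. Probab.* 9 (1981).

[HW] J. M. Harrison, R. Williams. Brownian models of open queueing networks with homogeneous customer populations. *Stochastics* 22 (1987).

[IPBKF] T. Ichiba, V. Papathanakos, A. Banner, I. Karatzas, R. Fernholz. Hybrid Atlas models. *Ann. Appl. Probab.* 21 (2011).

[JR] B. Jourdain, J. Reygner. Capital distribution and portfolio performance in the mean-field Atlas model. *Ann. Finance* 11 (2015). arXiv:1312.5660.

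[PP] S. Pal, J. Pitman. One-dimensional Brownian particle systems with rank-dependent drifts. *Ann. Appl. Probab.* 18 (2008).

[PY] J. Pitman, M. Yor. The two-parameter Poisson–Dirichlet distribution derived from a stable subordinator. *Ann. Probab.* 25 (1997).

[RA] A. Ruzmaikina, M. Aizenman. Characterization of invariant measures at the leading edge for competing particle systems. *Ann. Probab.* 33 (2005).

[Sa] A. Sarantsev. Infinite systems of competing Brownian particles. *Ann. Inst. H. Poincaré Probab. Statist.* 53 (2017).

[ST] A. Sarantsev, L.-C. Tsai. Stationary gap distributions for infinite systems of competing Brownian particles. *Electron. J. Probab.* 22 (2017), no. 56.
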